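# Property (T) and K-nuclear C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** N. Brown proved that a nuclear C\*-algebra with property (T) is the direct sum of a finite-dimensional algebra and an algebra with no tracial state. We prove the same conclusion for K-nuclear algebras, and hence for all algebras satisfying the UCT. A version also holds for property (T) subalgebras of such algebras. It follows that the reduced and full C\*-algebras of any countable group with an infinite Kazhdan subgroup are not K-nuclear and fail the UCT. This removes the Akemann–Ostrand hypothesis from a theorem of Skandalis.

## 1. Introduction

A separable unital C\*-algebra has *property (T)* if every Hilbert bimodule with a sequence of almost central unit vectors has a nonzero central vector [Be, Br]. The symbol $\otimes$ denotes the minimal tensor product.

A Kasparov $B$–$A$ cycle $(E,\rho,F)$ is *nuclear* if, for all $v_1,\dots,v_n\in E$, the map $B\to M_n(A)$, $b\mapsto[\langle v_i,\rho(b)v_j\rangle]$, is nuclear. A separable algebra $A$ is *K-nuclear* if $1_A\in KK(A,A)$ is represented by a nuclear cycle. It is *K-exact* if
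$$K_0(A\otimes D_0)\to K_0(A\otimes D)\to K_0(A\otimes D/D_0)$$
is exact for every separable $D$ and every ideal $D_0\subset D$.

We use two facts from [Sk88].

- An algebra KK-equivalent to a nuclear algebra is K-nuclear. In particular, every separable algebra satisfying the UCT is K-nuclear.
- If $A$ is K-nuclear, then $A\otimes_{\max}D\to A\otimes D$ is an isomorphism on K-theory for separable $D$. Hence $A$ is K-exact.

K-nuclear algebras need not be exact. Examples include $C^*(\mathbb F_2)$ and the unitized cone over any separable algebra.

### Previous results

Brown [Br], improving on Bekka [Be], proved that a nuclear algebra with property (T) is finite-dimensional plus traceless. Leung and Ng [LN] obtained the corresponding statement for their *strong* property (T), and left open whether the two properties coincide. Suzuki [Su] showed that if $A$ has a faithful trace with the Haagerup property, then subalgebras with strong relative property (T) are residually finite-dimensional.

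Skandalis [Sk88] proved that $C_r^*(\Gamma)$ is not K-nuclear for lattices $\Gamma$ in $Sp(n,1)$, $n\ge2$. His argument uses the Akemann–Ostrand property and applies to infinite biexact Kazhdan groups; see [STW, §3]. Kazhdan projections coming from groups were used to disprove exactness in [Wa], and exactness in K-theory in [Sk91, HLS, Oz, Šp].

### New results

**Theorem A.** *Let $B$ be a separable unital C\*-algebra with property (T), let $A$ be a separable K-nuclear C\*-algebra, and let $\varphi:B\to A$ be a \*-homomorphism. Then $B=B_0\oplus C$, where $B_0$ is finite-dimensional and every tracial state of $A$ vanishes on $\varphi(C)$. In particular:*

1. *A K-nuclear algebra with property (T) is the direct sum of a finite-dimensional algebra and an algebra with no tracial state.*
2. *In a K-nuclear algebra with a faithful tracial state, every C\*-subalgebra with property (T) is finite-dimensional.*

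Part 1 is Brown's theorem with nuclearity weakened to K-nuclearity.

**Corollary B.** *Let $\Gamma$ be a countable group containing an infinite subgroup with property (T). Then $C_r^*(\Gamma)$ and $C^*(\Gamma)$ are not K-nuclear. So they are not KK-equivalent to nuclear algebras, and they fail the UCT. The same holds for $D\rtimes_r\Gamma$ and $D\rtimes\Gamma$ whenever $D$ is separable and unital and has a $\Gamma$-invariant tracial state.*

To my knowledge this is new already for $C_r^*(SL_3(\mathbb Z))$.

**Theorem C.** *A separable unital K-exact (for example, exact) C\*-algebra with property (T) is the direct sum of a finite-dimensional algebra and an algebra with no amenable tracial state.*

The word "amenable" cannot be omitted, because $C_r^*(SL_3(\mathbb Z))$ is exact. For group algebras, Theorem C follows from the method of the papers on K-exactness cited above. That method needs a spectral gap, which Bekka's definition does not provide. Indeed, in §6 we answer the question of Leung and Ng: property (T) does not imply strong property (T).

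### Method

The main new tool is a real-valued index on $KK(B,A)$, obtained by compressing a Kasparov operator to the central vectors of a bimodule (§3). It is an analogue of the multiplicity of the trivial representation, which shows that infinite Kazhdan groups are not K-amenable [Cu]. Compact operators on a Hilbert module need not act compactly on the bimodule, but the trace makes them compact on its central vectors. The missing spectral gap is replaced by a type I argument (§2).

## 2. Projections onto central vectors

In §§2–4, $B$ is separable and unital and has property (T). A *bimodule* is a unital representation $H$ of $B^e=B\otimes_{\max}B^{op}$. We write $H^B$ for its space of central vectors and $P_H$ for the projection onto $H^B$. We put $H_c=\overline{\operatorname{span}}\,BH^B$, which is a sub-bimodule. Right multiplication by $c$ is denoted $R_c$.

There are $b_1,\dots,b_m\in B$ and $\kappa>0$ such that
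$$\Delta:=\sum_j|b_j\otimes1-1\otimes b_j^{op}|^2\ \ge\kappa\quad\text{on every bimodule with }H^B=0.\tag{1}$$
Otherwise, a direct sum of counterexamples along a dense sequence in $B$ would contradict property (T).

We use two results of Brown.

- [Br, Theorem 3.4] Each finite-dimensional irreducible representation $\pi$ has a central projection $z_\pi\in B$ with $\ker\pi=(1-z_\pi)B$. Inequivalent representations give orthogonal projections.
- [Br, Proposition 4.3] An algebra with property (T) and an amenable tracial state has a nonzero finite-dimensional quotient.

The index $\pi$ will range over equivalence classes of finite-dimensional irreducible representations of $B$.

Let $I\subset B^e$ be the intersection of the kernels of all bimodules with $H^B=0$.

**Lemma 1.**

(a) *For every bimodule $H$, we have $\overline{IH}=H_c$.*

(b) *$I$ is a type I C\*-algebra.*

(c) *Let $\alpha:B\to C$ and $\beta:B\to D$ be unital \*-homomorphisms. Suppose that for each $\pi$, either $\alpha(z_\pi)=0$ or $\beta(z_\pi)=0$. Then $\alpha\otimes\beta^{op}:B^e\to C\otimes D^{op}$ vanishes on $I$.*

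*Proof.* (a) The bimodule $H_c^\perp$ has no nonzero central vector, so $I$ annihilates it. Hence $IH\subset H_c$. Conversely, let $g$ be continuous with $g(0)=1$ and $g=0$ on $[\kappa,\infty)$. By (1), $g(\Delta)\in I$. This element fixes every central vector, so $H_c\subset\overline{IH}$.

(b) A nonzero nondegenerate factor representation of $I$ extends to $B^e$ with the same commutant. By (a), it has a central unit vector. This vector generates a copy of $L^2(B,\sigma)$ for a tracial state $\sigma$. On that subspace the commutant of $B^e$ is the centre of $\pi_\sigma(B)''$, which is abelian. So the commutant of the factor representation has a nonzero abelian projection, and the representation is of type I.

(c) Represent $C$ and $D$ faithfully and unitally on Hilbert spaces $K$ and $L$. Then $C\otimes D^{op}$ acts faithfully on the Hilbert–Schmidt operators $L\to K$. A nonzero central vector is a compact intertwiner $T$. An eigenspace of $T^*T$ for a nonzero eigenvalue then yields a finite-dimensional irreducible representation contained in both $\alpha$ and $\beta$. This is excluded, so $I$ acts as zero. ∎

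Suppose $\iota:B\to Q$ is a unital \*-homomorphism into a von Neumann algebra. A *$B$–$Q$ bimodule* is a Hilbert space with commuting unital actions of $B$ and $Q^{op}$, the second one normal. It is a $B$-bimodule via $\iota$. The centre $Z$ of $Q$ acts on the right and commutes with $B^e$, so $I\otimes Z$ acts as well.

**Lemma 2.** *Let $Q\neq0$ have a faithful normal finite trace $\tau$, and let $\iota(B)$ be weakly dense in $Q$. There are a nonzero projection $z\in Z$ and a positive $x\in I\otimes Z$ such that $x$ acts as $P_HR_z$ on every $B$–$Q$ bimodule $H$. In particular, if $Q$ is a factor, then $x\in I$ and $x$ acts as $P_H$.*

*Proof.* First consider $K=L^2(Q)$, which is separable. Let $I_K$ and $\mathcal A$ be the images of $I$ and $I\otimes Z$ in $\mathbb B(K)$. The commutant of $B^e$ on $K$ is $Z$. Since $K=K_c$, Lemma 1(a) shows that $I_K$ is weakly dense in $Z'$. Also $K^B=L^2(Z)$, so $P_K$ is an abelian projection of $Z'$ with central support $1$.

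By Lemma 1(b) and Glimm's theorem [Pe, 6.1.1 and 6.8.7], there is a nonzero positive $a\in I_K$ with $aI_Ka$ commutative. Its support $s$ is then an abelian projection of $Z'$, so $a=hs$ for some $h\in Z_+$. Choose $0<\delta<\|a\|$ and a continuous $g$ with $g(0)=0$ and $g=1$ on $[\delta,\infty)$. Then
$$q:=s\,1_{[\delta,\infty)}(h)=g(a)\,1_{[\delta,\infty)}(h)$$
is a nonzero abelian projection of $Z'$ that belongs to $\mathcal A$. Let $c$ be its central support. Abelian projections with the same central support are equivalent, so there is $v\in Z'$ with $v^*v=q$ and $vv^*=P_Kc$.

By Kaplansky's theorem, choose a bounded sequence $y_k\in I_K$ converging strongly to $v$. Write
$$q(y_k-v)^*(y_k-v)q=h_kq,\qquad h_k\in(Zc)_+.$$
The map $Zc\to Zq$ is a normal isomorphism, so $\tau(h_k)\to0$. Pass to a subsequence with $\sum_k k\,\tau(h_k)<\tau(c)$. By Markov's inequality, the projection $z=c\prod_k1_{[0,1/k]}(h_k)$ is nonzero. Moreover $\|y_kqz-vz\|^2\le1/k$. Hence $vz\in\mathcal A$, and $P_Kz=(vz)(vz)^*\in\mathcal A$. Let $x\in I\otimes Z$ be a positive lift of $P_Kz$.

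Now let $H$ be any $B$–$Q$ bimodule. By normality, $H_c$ is the closed span of the sub-bimodules $\overline{\xi Q}$ with $\xi\in H^B$. Both $x$ and $P_HR_z$ vanish on $H_c^\perp$. For $\xi\in H^B$, the functional $y\mapsto\langle\xi y,\xi\rangle$ is a normal trace on $Q$. It therefore equals $y\mapsto\langle\eta y,\eta\rangle$ for some $\eta\in L^2(Z)$. The map $\xi y\mapsto\eta y$ identifies $\overline{\xi Q}$ with a $B$–$Q$ sub-bimodule of $K$. So $x=P_HR_z$ on each $\overline{\xi Q}$, and hence on $H$. ∎

## 3. An index on KK-theory

**Proposition 3.** *Let $A$ be a σ-unital C\*-algebra with a tracial state $\tau$, and let $\varphi:B\to A$ be a \*-homomorphism with*
$$\tau(\varphi(1))>\sum_\pi\tau(\varphi(z_\pi)).$$
*Then there is a homomorphism $\operatorname{Ind}:KK(B,A)\to\mathbb R$ that vanishes on the classes of nuclear cycles and satisfies $\operatorname{Ind}[\varphi]>0$.*

We use two standard facts.

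- $KK(B,A)$ is the set of Kasparov cycles modulo unitary equivalence, operator homotopy and addition of degenerate cycles [Sk84], [Bl, 18.5.3].
- Let $\mathcal N$ be a von Neumann algebra with a faithful normal semifinite trace, and let $\mathcal J$ be the norm-closed ideal generated by the projections of finite trace. Let $P_\pm\in\mathcal N$ be projections, and let $T\in P_-\mathcal NP_+$ be invertible modulo $\mathcal J$ as an operator from the range of $P_+$ to that of $P_-$. Then its kernel and cokernel projections have finite trace. The difference of these traces, the *Breuer index*, is locally constant in the norm topology [CPRS, §3].

*Proof.* Let $M=\pi_\tau(A)''$, let $\psi=\pi_\tau\circ\varphi$, and let $Q_0$ be the weak closure of $\psi(B)$. By hypothesis, $z_0=\psi(1)-\sum_\pi\psi(z_\pi)$ is a nonzero central projection of $Q_0$. Lemma 2, applied to $Q_0z_0$, gives a nonzero central projection $z\le z_0$. Put
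$$Q=Q_0z,\qquad \iota(b)=\psi(b)z,\qquad N=Q'\cap zMz.$$
Then $\iota(z_\pi)=0$ for all $\pi$.

Let $(E,\rho,F)$ be a graded Kasparov $B$–$A$ cycle. Compression by $\rho(1)$ respects unitary equivalence, direct sums, operator homotopies, degeneracy and nuclearity. So we may take $\rho$ unital. Then $F^2-1$ and all $[F,\rho(b)]$ lie in $\mathbb K(E)$. Put
$$\widetilde H=E\otimes_AL^2(M),\qquad H=\widetilde Hz,\qquad P=P_H.$$
Here $H$ is regarded as a $B$–$Q$ bimodule, and operators on $E$ act on the first factor. Since $R_z=1$ on $H$, Lemma 2 gives
$$P\in\overline{\operatorname{span}}^{\,\|\cdot\|}\{\rho(b)R_c:b\in B,\ c\in Q\}.\tag{2}$$

Let $\mathcal N$ be the commutant of the right action of $N$ on $H$. Let $\operatorname{Tr}_N$ be its canonical semifinite trace associated with $\tau|_N$, and let $\mathcal J$ be the corresponding ideal. The algebra $\mathcal N$ contains $P$, the operators $R_c$ for $c\in Q$, and all operators coming from adjointable operators on $E$.

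**Step 1: $kP\in\mathcal J$ for every $k\in\mathbb K(E)$.**

As a right $N$-module, $H^B\cong\bigoplus_ip_iL^2(N)$ for some projections $p_i\in N$. Let $\xi_i\in H^B$ correspond to $p_i$. Then $\operatorname{Tr}_N(T)=\sum_i\langle T\xi_i,\xi_i\rangle$ for positive $T\in P\mathcal NP$, and
$$\langle\xi_iy,\xi_j\rangle=\delta_{ij}\,\tau(p_iy)\tag{3}$$
for $y\in N$.

We claim that (3) holds for all $y\in M$. Since $\xi_i=\xi_iz$, it suffices to take $y\in zMz$. For a unitary $u\in B$, centrality gives
$$\langle\xi_i\,\iota(u)y\iota(u)^*,\xi_j\rangle=\langle\rho(u)\xi_iy,\rho(u)\xi_j\rangle=\langle\xi_iy,\xi_j\rangle.$$
So the density in $L^1(zMz)$ of the normal functional $y\mapsto\langle\xi_iy,\xi_j\rangle$ commutes with $Q$. It therefore lies in $L^1(N)$, and so it equals $\delta_{ij}p_i$. This proves the claim.

Consequently, $L_i\hat y=\xi_iy$ defines right $M$-linear operators $L_i:L^2(M)\to\widetilde H$ with $L_j^*L_i=\delta_{ij}p_i$. In particular, $\sum_iL_iL_i^*\le1$.

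For $w\in E$, define $T_w:L^2(M)\to\widetilde H$ by $T_w\eta=w\otimes\eta$. The operator $m_i=T_w^*L_i$ commutes with the right action of $M$, so $m_i\in M$. Because $\tau$ is a trace,
$$\sum_i\|T_w^*\xi_i\|^2=\sum_i\|m_i\hat1\|^2=\sum_i\|m_i^*\hat1\|^2=\sum_i\|L_i^*(w\otimes\hat1)\|^2\le\tau(\langle w,w\rangle).$$
The rank-one operator $k=v\langle w,\cdot\rangle$ on $E$ acts on $\widetilde H$ as $T_vT_w^*$. Hence
$$\operatorname{Tr}_N(Pk^*kP)\le\|v\|^2\,\tau(\langle w,w\rangle)<\infty,$$
and so $kP\in\mathcal J$. Such operators span a dense subspace of $\mathbb K(E)$, which proves Step 1.

**Step 2: definition of the index.**

For $b\in B$ and $c\in Q$, Step 1 gives
$$[F,\rho(b)R_c]P=R_c[F,\rho(b)]P\in\mathcal J.$$
By (2), $(1-P)FP=[F,P]P\in\mathcal J$. Using Step 1 again,
$$(PFP)^2-P=P(F^2-1)P-PF(1-P)FP\in\mathcal J.$$
The projection $P$ is even; write $P=P_+\oplus P_-$. Since $F$ is odd, $P_-FP_+$ is invertible modulo $\mathcal J$, with inverse $P_+FP_-$. Define $\operatorname{Ind}(E,\rho,F)$ to be its Breuer index.

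This number is additive and invariant under unitary equivalence. It is constant along operator homotopies, because $P$ does not depend on $F$. For a degenerate cycle, $F^2=1$ and $F$ commutes with $P$ by (2), so the index is zero. Thus $\operatorname{Ind}$ is a homomorphism on $KK(B,A)$.

**Step 3: the class of $\varphi$.**

This class is represented by the trivially graded cycle $(\varphi(1)A,\varphi,0)$. Here $H=\psi(1)L^2(M)z$. A vector of $H$ is central exactly when it commutes with $Q_0$, and it then commutes with $z$. So $H^B=L^2(N)$ and $P_-=0$. Therefore $\operatorname{Ind}[\varphi]=\tau(z)>0$.

**Step 4: nuclear cycles.**

Let the cycle be nuclear, let $v\in E$, and put $\Phi_v(b)=\langle v,\rho(b)v\rangle$. Since $\Phi_v$ is nuclear, $\Phi_v\otimes\mathrm{id}$ is bounded from $B\otimes M^{op}$ to $A\otimes_{\max}M^{op}$ [BO, §3.8]. The vector functional of $v\otimes\hat1$ is
$$b\otimes y^{op}\longmapsto\langle\pi_\tau(\Phi_v(b))\,\hat1\,y,\hat1\rangle,$$
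so it is continuous for the minimal norm. The vectors $v\otimes\hat1$ are dense in $\widetilde H$. Hence the two actions on $\widetilde H$ extend to $B\otimes M^{op}$.

It follows that $B^e$ acts on $H$ through $\mathrm{id}\otimes\iota^{op}:B^e\to B\otimes Q^{op}$. By Lemma 1(c), $I$ acts as zero. By Lemma 1(a), $P=0$, so the index is zero. ∎

**Remark.** Suppose $B$ has a tracial state whose GNS algebra $M$ is a II$_1$ factor. Take $A=M$. Then $z=1$ and $N=\mathbb C$, so $\operatorname{Ind}$ maps $KK(B,M)$ onto $\mathbb Z$. The UCT would give $KK(B,M)\cong\operatorname{Hom}(K_0(B),\mathbb R)$, which is divisible. So the UCT fails for the specific pair $(B,M)$.

## 4. Finitely many finite-dimensional representations

Let $\pi_n:B\to\mathbb B(H_n)$ be a sequence of finite-dimensional irreducible representations. Let $S_n$ be the bimodule $\mathbb B(H_n)$ with the Hilbert–Schmidt inner product. Write $x_n$ for the action of $x\in B^e$ on $S_n$.

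The next lemma uses a minimal-rank choice in the spirit of Kun [Ku]; see also [ALT]. Those arguments rely on a spectral gap, which we do not have.

**Lemma 4.** *There are a positive $x\in I$ and projections $e_n\in\mathbb B(H_n)$ such that the operators $y_n=R_{e_n}x_nR_{e_n}$ satisfy $\|y_n^2-y_n\|<1/8$ and $\|y_n\|>1/2$ for infinitely many $n$.*

*Proof.* Let $r_n$ be the least rank of a nonzero $T\in S_n$ with
$$\langle\Delta T,T\rangle\le\tfrac\kappa2\langle T,T\rangle.\tag{4}$$
Such $T$ exist, for example $T=1$. Normalize the norm of $S_n$ by $\|T\|_2^2=\operatorname{Tr}(T^*T)/r_n$.

Fix a free ultrafilter $\omega$, and let $\mathcal H$ be the Hilbert space ultraproduct of the $S_n$. The algebra $\Pi=\prod_n\mathbb B(H_n)$ acts on both sides of $\mathcal H$, and $B$ acts through $(\pi_n)$. For a sequence $T=(T_n)$, put
$$d(T)=\lim_\omega\operatorname{rank}(T_n)/r_n.$$

The set $\mathfrak A=\{T\in\Pi:d(T)<\infty\}$ is a \*-ideal of $\Pi$. Let $\mathcal L$ be the closure of its image in $\mathcal H$. Let $\mathcal S_\varepsilon$ be the closure of the set of vectors that have a representative with $d\le\varepsilon$, and put $\mathcal S=\bigcap_{\varepsilon>0}\mathcal S_\varepsilon$. Rank is subadditive, so $\mathcal S$ is a closed subspace. Both $\mathcal L$ and $\mathcal S$ are invariant under the two actions of $\Pi$. They are orthogonal, because
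$$|\langle S,T\rangle|\le d(S)^{1/2}\,\|S\|_2\,\|T\|_\infty\qquad(T\in\mathfrak A).$$

**Step 1: every vector $T$ with $d(T)<\infty$ lies in $\mathcal L\oplus\mathcal S$.**

The truncations $T^{(t)}=(T_n1_{[0,t]}(|T_n|))$ belong to $\mathfrak A$. They have orthogonal increments and bounded $2$-norms, so they converge in $\mathcal L$ as $t\to\infty$. Since $d(T-T^{(t)})\le\|T\|_2^2/t^2$, the remainders converge to a vector of $\mathcal S$.

**Step 2: $I\mathcal S=0$ and $\mathcal L^B\ne0$.**

By the definition of $r_n$, we have $\langle\Delta\xi,\xi\rangle\ge\frac\kappa2\|\xi\|_2^2$ for $\xi\in\mathcal S_{1/2}$. Hence $\mathcal S^B=0$, and so $I\mathcal S=0$.

Choose unit vectors $T_n$ of rank $r_n$ satisfying (4). By Step 1, they define a unit vector $\xi\in\mathcal L\oplus\mathcal S$ with $\langle\Delta\xi,\xi\rangle\le\kappa/2$. By (1), $\mathcal L\oplus\mathcal S$ has a nonzero central vector. It must lie in $\mathcal L$.

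**Step 3: admissible projections.**

Call a projection $e\in\mathfrak A$ *admissible* if it defines a nonzero central vector of $\mathcal H$. In that case $e_n$ is nonzero and satisfies (4) for $\omega$-almost all $n$, so $d(e)\ge1$. We show that admissible projections exist.

The space $\mathcal L^B$ is closed under adjoints, so it contains a nonzero vector $T=(T_n)$ with $T_n=T_n^*$. For $t>0$, put
$$e^t=(1_{(t,\infty)}(|T_n|)),\qquad m(t)=d(e^t)\le\|T\|_2^2/t^2.$$
If $m(t)=0$, then $Te^t\in\mathcal S$, so $|\langle T,S\rangle|\le t\,d(S)\|S\|_\infty$ for all $S\in\mathfrak A$. This cannot hold for every $t>0$, because $0\neq T\in\mathcal L$. Since $m$ is nonincreasing, it has a continuity point $t$ with $m(t)>0$.

Let $g_\delta(s)=\min\{1,(|s|-t)_+/\delta\}$. Computing in an eigenbasis of $T_n$ gives
$$\|[\pi_n(b),g_\delta(T_n)]\|_2\le\delta^{-1}\|[\pi_n(b),T_n]\|_2.$$
So $(g_\delta(T_n))$ is a central vector. Its squared distance from $e^t$ is at most $m(t)-m(t+\delta)$, which tends to $0$ with $\delta$. Hence $e^t$ is admissible.

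**Step 4: reduction to a factor.**

Let $d_0\ge1$ be the infimum of $d$ over all admissible projections. Choose an admissible $e=(e_n)$ with $d(e)<2d_0$. Let
$$W=e\Pi e/\{y:\|y\|_2=0\}.$$
This is the tracial ultraproduct of the algebras $\mathbb B(e_nH_n)$, a finite von Neumann algebra. Since $e$ is a central vector, $\iota(b)=(e_n\pi_n(b)e_n)$ defines a unital \*-homomorphism $\iota:B\to W$.

A nontrivial projection of $\iota(B)'\cap W$ would lift to a projection $e'\le e$ in $\Pi$. Both $e'$ and $e-e'$ would be admissible, giving $d(e)\ge2d_0$. So there is no such projection, and $Q=\iota(B)''\subset W$ is a factor. Let $x\in I$ be the element given by Lemma 2 for $Q$.

For $T\in\mathfrak Ae$ and $y\in e\Pi e$, we have $\|Ty\|_2\le\|T\|_\infty\|y\|_2$. So the right action of $e\Pi e$ on $\mathcal Le$ descends to a normal action of $W$. Moreover $Tb=T\iota(b)$ in $\mathcal H$ for $b\in B$, because $\|eb(1-e)\|_2=0$. Thus $\mathcal Le$ is a sub-bimodule of $\mathcal H$ whose structure comes from a $B$–$Q$ bimodule. On it, $x$ acts as the projection onto the central vectors, which include $e\ne0$.

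By Step 1, $\mathcal He=\mathcal Le\oplus\mathcal Se$. By Step 2, $x$ vanishes on $\mathcal Se$. Therefore $R_exR_e$ is a nonzero projection on $\mathcal H$. The norm of an ultraproduct of operators is the $\omega$-limit of their norms. Hence $\lim_\omega\|y_n^2-y_n\|=0$ and $\lim_\omega\|y_n\|=1$. ∎

We can now apply the K-theoretic mechanism of [Sk91, HLS, Oz].

**Proposition 5.** *Let $A$ be K-exact and let $\varphi:B\to A$ be a \*-homomorphism. Then the set*
$$\Sigma=\{\pi:\tau(\varphi(z_\pi))\ne0\text{ for some tracial state }\tau\text{ of }A\}$$
*is finite.*

*Proof.* Suppose $\pi_1,\pi_2,\dots$ are distinct elements of $\Sigma$, and write $z_n=z_{\pi_n}$. Apply Lemma 4, and pass to a subsequence so that its inequalities hold for all $n$. Let $\beta=(\pi_n):B\to\prod_n\mathbb B(H_n)$, let $e=(e_n)$, and let $D_0=\bigoplus_n\mathbb B(H_n)$. Let $D$ be the separable C\*-algebra generated by $\beta(B)$, $e$ and $D_0$. Put
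$$y=(1\otimes e^{op})\,(\mathrm{id}\otimes\beta^{op})(x)\,(1\otimes e^{op})\in B\otimes D^{op}.$$

The coordinate maps embed $B\otimes D^{op}$ in $\prod_nB\otimes\mathbb B(H_n)^{op}$. Apply Lemma 1(c) to the maps $B\to(1-z_n)B$ and $\pi_n$. It shows that the $n$-th coordinate of $y$ lies in $z_nB\otimes\mathbb B(H_n)^{op}\cong\mathbb B(S_n)$, where it equals $y_n$. Hence $\|y^2-y\|\le1/8$, and $1/2$ is not in the spectrum of $y$. So $p=1_{(1/2,\infty)}(y)$ is a projection in $B\otimes D^{op}$. Each coordinate $p_n$ is a nonzero projection in $z_nB\otimes\mathbb B(H_n)^{op}$.

Every $\beta(z_\pi)$ lies in $D_0$. By Lemma 1(c), $y$, and hence $p$, maps to zero in $B\otimes(D/D_0)^{op}$. By K-exactness, the class of $(\varphi\otimes\mathrm{id})(p)$ comes from
$$K_0(A\otimes D_0^{op})=\bigoplus_nK_0(A\otimes\mathbb B(H_n)^{op}).$$
Thus $[(\varphi\otimes\mathrm{id})(p_n)]=0$ for all large $n$.

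On the other hand, for each $n$ there is a tracial state $\tau$ with $\tau(\varphi(z_n))\ne0$. Then $(\tau\circ\varphi)\otimes\operatorname{Tr}$ is a faithful trace on the matrix algebra $z_nB\otimes\mathbb B(H_n)^{op}$. So $\tau\otimes\operatorname{Tr}$ is strictly positive on $(\varphi\otimes\mathrm{id})(p_n)$, whose class is therefore nonzero. This is a contradiction. ∎

## 5. Proofs of the main results

*Proof of Theorem A.* The algebra $A$ is K-exact, so the set $\Sigma$ of Proposition 5 is finite. Put $f=\sum_{\pi\in\Sigma}z_\pi$, $B_0=fB$ and $C=(1-f)B$. Then $B=B_0\oplus C$, and $B_0$ is finite-dimensional.

Since $1_A$ is represented by a nuclear cycle, so is $[\varphi]=\varphi^*(1_A)$. By Proposition 3, every tracial state $\tau$ of $A$ satisfies
$$\tau(\varphi(1))=\sum_\pi\tau(\varphi(z_\pi))=\tau(\varphi(f)).$$
So $\tau$ vanishes on $\varphi(C)$.

For part 1, take $\varphi=\mathrm{id}$ and note that a tracial state of $C$ extends to one of $B$. For part 2, take $\varphi$ to be the inclusion; faithfulness of the trace forces $C=0$. ∎

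*Proof of Corollary B.* Let $\Lambda\le\Gamma$ be infinite with property (T). Then $B=C^*(\Lambda)$ has property (T) [Be]. Each algebra $A$ in the statement receives a canonical homomorphism from $B$. It also has a tracial state that pulls back to the canonical trace of $B$. The GNS space of that trace is $\ell^2(\Lambda)$, so the trace does not factor through a finite-dimensional algebra. By Theorem A, $A$ is not K-nuclear. ∎

*Proof of Theorem C.* Apply Proposition 5 with $A=B$ and $\varphi=\mathrm{id}$. The trace $\operatorname{tr}\circ\pi$ shows that every $\pi$ lies in $\Sigma$, so there are only finitely many $\pi$. Let $f=\sum_\pi z_\pi$. Then $fB$ is finite-dimensional. The quotient $(1-f)B$ has property (T) and no nonzero finite-dimensional representation. By [Br, Proposition 4.3], it has no amenable tracial state. ∎

## 6. Property (T) does not imply strong property (T)

An algebra $B$ has *strong property (T)* if $\|\xi_i-P_H\xi_i\|\to0$ for every almost central net of unit vectors $(\xi_i)$ in every bimodule $H$ [LN, §2].

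**Proposition 6.** *There is a separable unital C\*-algebra that has property (T) but not strong property (T).*

*Proof.* Let $G=C^*(SL_3(\mathbb Z))$. Enumerate its infinitely many projections $z_\pi$ as $z_1,z_2,\dots$, and let $J=\bigoplus_nz_nG$ be the ideal they generate. Put
$$B=\begin{pmatrix}G&J\\J&G\end{pmatrix}\subset M_2(G),\qquad w_n=\operatorname{diag}(z_n,z_n).$$
Each $w_n$ is central in $B$, and $w_nB$ is a full matrix algebra. The diagonal subalgebra $D\cong C^*(SL_3(\mathbb Z)\times\mathbb Z/2)$ has property (T) [Be].

Let $H$ be a $B$-bimodule with almost central unit vectors. It has a nonzero $D$-central vector $\xi$, and $w_n\xi=\xi w_n$ for all $n$. If all these vectors vanish, then $M_2(J)$ annihilates $\xi$ on both sides. Since $B=D+M_2(J)$, the vector $\xi$ is then $B$-central. Otherwise, some $w_nHw_n$ is a nonzero bimodule over the matrix algebra $w_nB$. It is a multiple of $L^2(w_nB)$, so it contains a nonzero $B$-central vector. Thus $B$ has property (T).

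In $H=\bigoplus_nL^2(w_nB,\operatorname{tr})$, the unit vectors $\eta_n=\operatorname{diag}(z_n,-z_n)$ are orthogonal to $H^B=\bigoplus_n\mathbb Cw_n$. But for $b=(b_{ij})\in B$,
$$\|b\eta_n-\eta_nb\|\le2\max\{\|z_nb_{12}\|,\|z_nb_{21}\|\}\to0.$$
So $B$ does not have strong property (T). ∎
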